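\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,text={16cm,22.5cm},centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\numberwithin{equation}{section}
\newcommand{\qed}{\hglue 0pt\hfill$\square$\par\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \textit{#2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\var}{var}
\newcommand{\bu}{\mathbf{u}}\newcommand{\bv}{\mathbf{v}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}\newcommand{\bz}{\mathbf{z}}\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}\newcommand{\be}{\mathbf{e}}\newcommand{\bb}{\mathbf{b}}
\newcommand{\bq}{\mathbf{q}}\newcommand{\bL}{\mathbf{L}}\newcommand{\bU}{\mathbf{U}}
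\newcommand{\bX}{\mathbf{X}}\newcommand{\bE}{\mathbf{E}}
\newcommand{\bsig}{\boldsymbol{\sigma}}\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\rn}{{\rm n}}\newcommand{\rt}{{\rm t}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cN}{\mathcal{N}}

\title{Elastic Contact Problems with Coulomb Friction in 3D:\\ Incremental Solutions for Arbitrary Friction\\ and Existence of Quasi-static Evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ballard and Iurlano have proved that the two-dimensional quasi-static elastic contact problem with Coulomb friction is solvable under a condition on the friction coefficient. For isotropic bodies, we prove solvability in every dimension and under a strictly weaker condition. The main step is the existence of a solution to the incremental (or static) Signorini--Coulomb problem in every dimension, \emph{with no bound on the friction coefficient}. It follows from two estimates that hold for arbitrary friction: an $H^1$ estimate of the gap and an $L\log L$ estimate of the contact pressure. We also show that the quasi-static theorem cannot be made unconditional. For an elastic ball with an arbitrarily small friction coefficient, there may be no right-continuous solution of bounded variation.
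\end{abstract}

\section{Introduction}

An elastic body rubbing on a rigid obstacle may follow a slow load smoothly, or it may slip abruptly and vibrate. The quasi-static contact problem with Coulomb friction is the simplest continuum model in which these two behaviours can be told apart. Ballard and Iurlano~\cite{BI2} formulated it for right-continuous functions with bounded variation in time. Their main theorem \cite[Theorem~2.9]{BI2} provides a solution, absolutely continuous if the load is, when the friction coefficient satisfies an inequality called condition~$\mathscr C$. It is confined to plane bodies, because it rests on a compactness property that is known only in dimension two~\cite{BI1}. Both articles leave the three-dimensional case open. In that case, even a single time step has been solved only for small friction.

We prove three results for isotropic, possibly heterogeneous, bodies in any dimension $N\geq2$.
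\begin{itemize}
\item The problem on one time step has a solution for every friction coefficient (Theorem~\ref{th:inc}).
\item The quasi-static problem has a solution under condition~$\mathscr C$, and more generally whenever the increment of displacement on one time step is controlled by the increment of load (Theorem~\ref{th:qs}).
\item Without such a hypothesis there may be no solution, even for small friction (Theorem~\ref{th:no}). It was suggested after Theorem~2.9 in~\cite{BI2} that solvability on one time step should always give a solution of bounded variation. With the notion of solution adopted there, this is false.
\end{itemize}

The domain, the moduli, the friction coefficient and the loads have the same regularity as in~\cite{BI2}. The initial gap is assumed to be locally $H^1$, and not just $H^{1/2}$. We do not treat anisotropic bodies, which \cite{BI1,BI2} cover in the plane under a further bound on the friction. The obstruction in Theorem~\ref{th:no} is a jump forced at the initial time, and we do not know whether unconditional existence holds for a wider notion of solution that allows such jumps.

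\subsection{Formulation of the problem}

The body occupies $\Omega\subset\mathbb R^N$. It is clamped on $\Gamma_U$, loaded on $\Gamma_T$, and may touch the obstacle on $\Gamma_C$, where the initial gap is $g$ and the friction coefficient is $f$. Vectors on the boundary are written $\bv=v_\rn\bn+\bv_\rt$, with $\bn$ the outward unit normal. Let $\bt=\bsig(\bu)\bn$ be the traction and $p=-t_\rn$ the contact pressure. For $s\in[0,S]$, the displacement $\bu(s)$ should satisfy:
\begin{equation}\label{eq:formal}
\left\{\quad\begin{aligned}
&\dv\bsig(\bu)+\mathbf F=\mathbf 0\ \text{ in }\Omega,\qquad \bu=\mathbf 0\ \text{ on }\Gamma_U,\qquad \bt=\mathbf T\ \text{ on }\Gamma_T,\\
&u_\rn\leq g,\qquad p\geq0,\qquad p\,(g-u_\rn)=0\quad\text{ on }\Gamma_C,\\
&|\bt_\rt|\leq fp,\qquad \bt_\rt\cdot\dot\bu_\rt=-fp\,|\dot\bu_\rt|\quad\text{ on }\Gamma_C.
\end{aligned}\right.
\end{equation}
This is the \emph{quasi-static} problem. An implicit time step replaces $\dot\bu$ by $\bu-\bw$, where $\bw$ is the previous displacement, and gives the \emph{incremental} problem. The case $\bw=\mathbf 0$ is the classical static Signorini--Coulomb problem.

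\subsection{Historical background}

The problem goes back to Duvaut and Lions~\cite{DL}. Its difficulty is that the friction term multiplies a pressure in $H^{-1/2}$ by a slip in $H^{1/2}$, while the energy gives only weak compactness of each factor. Ne\v cas, Jaru\v sek and Haslinger~\cite{NJH}, Jaru\v sek~\cite{J}, and Eck and Jaru\v sek~\cite{EJ} gained compactness by estimating tangential translations of the solution. This requires $f$ to lie below a threshold depending on the moduli. Andersson~\cite{A} solved the quasi-static problem under that restriction and a second smallness condition.

Ballard and Iurlano~\cite{BI1} removed the threshold for the incremental problem in plane isotropic elasticity, using pseudomonotone operators. They built their quasi-static theory~\cite{BI2} on this result. They also showed that a continuous load can force a jump in the model with two degrees of freedom studied by Klarbring~\cite{K}. For a continuum, they exhibited a jumping solution, without excluding other solutions.

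\subsection{General overview of the strategy}

The following formal computation motivates the proof. On the boundary of a homogeneous isotropic half-space, the Boussinesq--Cerruti formulae read:
\begin{equation}\label{eq:BC}
\Delta u_\rn=c_1\,(-\Delta)^{1/2}p-c_2\dv\bt_\rt,\qquad c_1>0.
\end{equation}
Multiply by the gap $h=g-u_\rn\geq0$ and integrate. The traction is carried by the set where $h$ attains its minimum $0$. On that set, $\nabla h=\mathbf 0$ and $(-\Delta)^{1/2}h\leq0$. The friction term therefore disappears, and $\|\nabla h\|_{L^2}\leq\|\nabla g\|_{L^2}$, whatever $f$ is.

Once $u_\rn$ is controlled in $H^1$, identity~\eqref{eq:BC} says that the harmonic extension of $c_1p\,\bn-c_2\bt_\rt$ is divergence-free up to a controlled error. Its boundary values lie in a cone around $\bn$. We show that such a field is bounded in $L\log L$ on the boundary, however wide the cone. The pressures are then equi-integrable, which permits passing to the limit in the friction term.

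The second estimate is akin to the theorem of M.~Riesz and Stein~\cite{St} on nonnegative functions with integrable Riesz transforms, and to results on cone-valued fields under differential constraints~\cite{ADHRS,GRS,GR}. We do not use these results. Our proof relies on an elementary form of Dahlberg's bilinear estimate~\cite{D}.

Section~\ref{sec:set} states the results and Section~\ref{sec:ex} gives the example of non-existence. Sections~\ref{sec:inc} and~\ref{sec:qs} contain the proofs of the two existence theorems.

\section{Setting of the problem and main results}\label{sec:set}

\subsection{Geometry and traces}

The following assumptions are in force throughout.
\begin{itemize}
\item $\Omega\subset\mathbb R^N$, $N\geq2$, is a bounded connected open set of class $C^{1,1}$. Its boundary $\Gamma$ is covered by the closures of three disjoint relatively open sets $\Gamma_U\neq\emptyset$, $\Gamma_T$, $\Gamma_C$. The set $\Gamma_C$ is Lipschitz and at positive distance from $\Gamma_U$.
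\item $\bsig(\bu)=\lambda(\dv\bu)\mathbf I+\mu(\nabla\bu+{}^t\nabla\bu)$, where $\lambda,\mu\in W^{1,\infty}(\Omega)$, $\inf\mu>0$ and $\inf(N\lambda+2\mu)>0$. Hence $\gamma:=(\lambda+2\mu)/\mu$ is Lipschitz and $\inf\gamma>1$.
\item $f\in W^{1,\infty}(\Gamma_C)$ is nonnegative, and $g\in H^{1/2}(\Gamma_C)\cap H^1_{\rm loc}(\Gamma_C)$.
\end{itemize}
Set $a(\bu,\bv):=\int_\Omega\bsig(\bu):\nabla\bv$ and $\|\bv\|_a:=a(\bv,\bv)^{1/2}$. By Korn's inequality, $\|\cdot\|_a$ is equivalent to the $H^1$ norm on
\[
V:=\bigl\{\bv\in H^1(\Omega;\mathbb R^N)\bigm|\bv=\mathbf 0\text{ on }\Gamma_U\bigr\}.
\]
A \emph{load} is a pair $\bL=(\mathbf F,\mathbf T)\in Y:=L^2(\Omega;\mathbb R^N)\times L^2(\Gamma_T;\mathbb R^N)$. We write $\|\bL\|:=\|\mathbf F\|_{L^2}+\|\mathbf T\|_{L^2}$ and $\bL(\bv):=\int_\Omega\mathbf F\cdot\bv+\int_{\Gamma_T}\mathbf T\cdot\bv$.

The trace maps $V$ onto $H^{1/2}(\Gamma_C;\mathbb R^N)$. The dual of $H^{1/2}(\Gamma_C)$ is denoted by $H^{-1/2}(\Gamma_C)$, and the pairing by $\langle\cdot,\cdot\rangle$. Compactly supported Lipschitz functions are dense in $H^{1/2}(\Gamma_C)$, and taking a modulus or truncating does not increase the norm of this space. If $p\in H^{-1/2}(\Gamma_C)$ is a nonnegative integrable function, truncation and monotone convergence show that $pz\in L^1$ and $\langle p,z\rangle=\int_{\Gamma_C}pz$ for all $z\in H^{1/2}(\Gamma_C)$.

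\subsection{The incremental problem}

For $\bu,\bv\in V$, $p\in H^{-1/2}(\Gamma_C)$ and $\bL\in Y$, set:
\[
\Phi(\bu,p,\bL;\bv):=a(\bu,\bv)-\bL(\bv)+\bigl\langle p,v_\rn+f|\bv_\rt|\bigr\rangle.
\]
When $p\geq0$, this is a positively homogeneous and subadditive function of $\bv$.

\begin{defi}\label{def:inc}
The pair $(\bu,p)$ is \emph{admissible} for $\bL$ if:
\[
p\geq0,\qquad u_\rn\leq g\text{ on }\Gamma_C,\qquad\langle p,g-u_\rn\rangle=0,\qquad\forall\bv\in V,\quad\Phi(\bu,p,\bL;\bv)\geq0.
\]
It \emph{solves the incremental problem} with data $(\bL,\bw)\in Y\times V$ if, in addition, $\Phi(\bu,p,\bL;\bu-\bw)=0$.
\end{defi}

By homogeneity, the two conditions on $\Phi$ say that $\bu$ minimizes $\bv\mapsto\Phi(\bu,p,\bL;\bv-\bw)$. This is the variational inequality of \cite[Definition~2.2]{BI2}. For an admissible pair, testing with $\pm\bv$ gives:
\begin{equation}\label{eq:p}
\langle p,v_\rn\rangle=\bL(\bv)-a(\bu,\bv)\qquad\text{whenever }\bv_\rt=\mathbf 0\text{ on }\Gamma_C.
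\end{equation}
Thus $p$ is a bounded linear function of $(\bu,\bL)$.

\begin{theo}\label{th:inc}
For all data $(\bL,\bw)\in Y\times V$, the incremental problem has a solution. More precisely, if $\|\bL\|+\|\bw\|_a\leq R$, there is a solution such that $p\in L^1(\Gamma_C)$ and, for every compact set $\Sigma\subset\Gamma_C$:
\begin{equation}\label{eq:reg}
\|\bu\|_a+\int_\Sigma\Bigl(|\nabla_\Gamma u_\rn|^2+p\log(1+p)\Bigr)\leq C_{R,\Sigma}.
\end{equation}
The constant depends on $(\bL,\bw)$ only through $R$.
\end{theo}

\subsection{The quasi-static problem and statement of the solvability result}

Let $BV^+([0,S];H)$ be the space of right-continuous functions of bounded variation with values in $H$. The derivative $\dot\bu$ of $\bu\in BV^+([0,S];V)$ is the $V$-valued measure with $\dot\bu(\left]r,r'\right])=\bu(r')-\bu(r)$ and no mass at $0$. We abbreviate $\Phi_s:=\Phi(\bu(s),p(s),\bL(s);\cdot)$. If $\dot\bu=\by\,\varpi$ for a positive measure $\varpi$, we set $\int\Phi_s(\dot\bu):=\int\Phi_s(\by(s))\,{\rm d}\varpi$. This does not depend on the choice of $\varpi$.

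\begin{defi}\label{def:qs}
Let $\bL\in BV^+([0,S];Y)$ and let $(\bu_0,p_0)$ be admissible for $\bL(0)$. A \emph{solution of the quasi-static problem} is a pair $(\bu,p)\in BV^+([0,S];V\times H^{-1/2}(\Gamma_C))$ such that $\bu(0)=\bu_0$, $(\bu(s),p(s))$ is admissible for $\bL(s)$ for every $s$, and $\int_{[0,S]}\Phi_s(\dot\bu)=0$.
\end{defi}

Definition~2.6 in~\cite{BI2} asks for the same contact conditions, and for $\int\Phi_s(\bv)\geq\int\Phi_s(\dot\bu)$ for all $V$-valued measures $\bv$. Homogeneity and the use of Dirac masses show that the two definitions agree.

\begin{defi}
\emph{Condition $\mathscr S$} holds for $\bL\in BV^+([0,S];Y)$ if there is a constant $K$ with the following property. Whenever $s_1\leq s_2$, $(\bu_1,p_1)$ is admissible for $\bL(s_1)$, and $(\bu_2,p_2)$ solves the incremental problem with data $(\bL(s_2),\bu_1)$, one has:
\[
\|\bu_2-\bu_1\|_a\leq K\,\|\bL(s_2)-\bL(s_1)\|.
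\]
\end{defi}

\begin{theo}\label{th:qs}
Let $\bL\in BV^+([0,S];Y)$ satisfy condition $\mathscr S$. For every admissible initial state, the quasi-static problem has a solution such that:
\begin{equation}\label{eq:lip}
\|\bu(s')-\bu(s)\|_a\leq K\var(\bL;[s,s']),\qquad0\leq s\leq s'\leq S.
\end{equation}
If $\bL$ is absolutely continuous, then so is $(\bu,p)$, and $\Phi_s(\dot\bu(s))=0$ for almost all $s$.
\end{theo}

Let us compare with \cite[Definition~2.7]{BI2}. Condition~$\mathscr C$ requires some $\vartheta<1$ such that any two pairs $(\bu_i,p_i)$, admissible for $\bL(s_i)$, satisfy:
\begin{equation}\label{eq:C}
\bigl\langle p_1-p_2,f|\bv_\rt|\bigr\rangle\leq\vartheta\|\bv\|_a\bigl(\|\bv\|_a+\|\bL(s_2)-\bL(s_1)\|\bigr),\qquad\bv:=\bu_2-\bu_1.
\end{equation}
It implies condition~$\mathscr S$, as shown in \cite[Proposition~2.8]{BI2}. Indeed, for the pairs in condition~$\mathscr S$ we have $\Phi(\bu_2,p_2,\bL(s_2);\bv)=0\leq\Phi(\bu_1,p_1,\bL(s_1);\bv)$ and $\langle p_1-p_2,v_\rn\rangle\leq0$. Hence $\|\bv\|_a^2\leq(\bL(s_2)-\bL(s_1))(\bv)+\langle p_1-p_2,f|\bv_\rt|\rangle$, and \eqref{eq:C} concludes.

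\medskip
\noindent\textbf{Remark.} Condition~$\mathscr S$ is strictly weaker, because condition~$\mathscr C$ depends on the unit of stress. Take smooth $\Omega,\lambda,\mu$, take $g=0$, and take a constant $f>0$ so small that \eqref{eq:C} holds for all loads. By scaling, condition~$\mathscr S$ holds for all loads when the moduli are multiplied by any $\epsilon>0$. Now pick a smooth $\bu\in V$ with $u_\rn=0$ and $\bu_\rt\not\equiv\mathbf 0$ on $\Gamma_C$. By modifying it in a thin layer, without changing its trace, we can make its traction on $\Gamma_C$ an arbitrarily large constant pressure $p$ while $\|\bu\|_a$ stays bounded. So we may assume $\langle p,f|\bu_\rt|\rangle>\|\bu\|_a^2$. The pair $(\bu,p)$ is admissible for some load $\bL_1$. For the moduli $\epsilon\lambda,\epsilon\mu$ and the load $s\mapsto s\epsilon\bL_1$ on $[0,1]$, inequality~\eqref{eq:C} applied to $(\bu,\epsilon p)$ and $(\mathbf 0,0)$ would give $\langle p,f|\bu_\rt|\rangle\leq\|\bu\|_a(\|\bu\|_a+\sqrt\epsilon\,\|\bL_1\|)$. This fails for small $\epsilon$.

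\medskip
The last theorem shows that condition~$\mathscr S$ can neither be dropped, nor be replaced by a bound on $\|f\|_{L^\infty}$ depending only on the material.

\begin{theo}\label{th:no}
Let $\Omega$ be the unit ball of $\mathbb R^N$, let $\lambda,\mu$ be constant, and let $g=0$ and $0<\alpha<1/4$. There exist sets $\Gamma_U,\Gamma_T,\Gamma_C$, a smooth friction coefficient with $0<f<3\alpha$, a smooth load which is affine in time, and a smooth admissible initial state, for which the quasi-static problem has no solution on any interval $[0,S]$, $S>0$.
\end{theo}

\section{An example without solution: proof of Theorem~\ref{th:no}}\label{sec:ex}

The ball will be wedged like a plug in a slightly tapered seat, at the limit of self-locking, and then pushed outwards. Let $\bb$ be the last vector of the canonical basis, and set:
\[
\Gamma_C:=\{x\in\Gamma\mid-2\alpha<x_N<-\alpha\},\qquad\beta:=(1-x_N^2)/|x_N|\quad\text{on }\Gamma_C.
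\]
Fix a nonzero function $0\leq\omega\in C^\infty_c(\Gamma_C)$ depending only on $x_N$. The construction involves a small parameter $m>0$, and the constants $C,C_1$ do not depend on it.

On the sphere, a rigid motion $\mathbf c+\mathbf Wx$ has normal part $\mathbf c\cdot x$ and tangential part $\mathbf c_\rt+\mathbf Wx$. If the former vanishes on an open set, it vanishes identically. If the latter does, analyticity and parity show that the motion is zero. Korn's inequality modulo rigid motions therefore gives, for all $\bz\in H^1(\Omega;\mathbb R^N)$:
\begin{equation}\label{eq:korn}
\|\bz\|_{H^1}^2\leq C\Bigl(\|\bz\|_a^2+\int_\Gamma\omega|\bz_\rt|^2\Bigr),\qquad\|z_\rn\|_{H^{1/2}(\Gamma_C)}\leq C\Bigl(\|\bz\|_a+\int_\Gamma\omega|z_\rn|\Bigr).
\end{equation}

\step{1}{A test field close to a translation.}
Points have zero $H^1$ capacity. So there is a smooth $\chi$, equal to $1$ on $\{x_N\leq1/2\}$ and to $0$ near the pole $\bb$, with $\|1-\chi\|_{H^1(\Omega)}\leq m$. Let $\Gamma_U$ be a polar cap on which $\chi=0$, and $\Gamma_T:=\Gamma\setminus(\overline\Gamma_U\cup\overline\Gamma_C)$. Define $\bpsi\in V$ by the coercive problem:
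\begin{equation}\label{eq:psi}
\forall\bv\in V,\qquad a(\bpsi,\bv)+m\int_\Gamma\omega\,\bpsi_\rt\cdot\bv_\rt=-m\int_\Gamma\omega\beta\,v_\rn.
\end{equation}
The field $\bt^*:=-\omega(\beta\bn+\bb_\rt)$ is a function of $x_N$ times $(x_1,\dots,x_{N-1},0)$. By symmetry it does no work on rigid motions, so $|\int_\Gamma\bt^*\cdot\bz|\leq C\|\bz\|_a$ for all $\bz$. For $\bz:=\bpsi-\chi\bb$, equation~\eqref{eq:psi} gives:
\[
\|\bz\|_a^2+m\int_\Gamma\omega|\bz_\rt|^2=m\int_\Gamma\bt^*\cdot\bz-a(\chi\bb,\bz)\leq Cm\|\bz\|_a.
\]
Hence $\|\bz\|_a\leq Cm$ and $\int_\Gamma\omega|\bz_\rt|^2\leq Cm$. By~\eqref{eq:korn}, $\bpsi\to\bb$ in $H^1$ as $m\to0$. In $\{x_N<1/2\}$, the field $\bz$ solves the homogeneous Lamé system with traction $m(\bt^*-\omega\bz_\rt)$. By elliptic regularity, $\bpsi$ is smooth on $\overline\Gamma_C$ and tends to $\bb$ uniformly there.

\step{2}{The data.}
For small $m$, define on $\Gamma_C$:
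\[
f:=-\psi_\rn/|\bpsi_\rt|,\qquad p_0:=\omega|\bpsi_\rt|/f,\qquad\bt_0:=-p_0\bn-\omega\bpsi_\rt,
\]
and extend $p_0,\bt_0$ by zero. As $f\to|x_N|(1-x_N^2)^{-1/2}$ uniformly, we have $0<f<3\alpha$ for small $m$. Moreover:
\begin{equation}\label{eq:data}
\psi_\rn+f|\bpsi_\rt|=0,\qquad\bt_0\cdot\bpsi=0,\qquad\omega\leq Cp_0,\qquad|p_0-\omega\beta|\leq\kappa_mp_0,\quad\text{with }\kappa_m\to0.
\end{equation}
Choose a smooth $\bu_0$ with $\bu_0=\mathbf 0$ and $\bsig(\bu_0)\bn=\bt_0$ on $\Gamma$; this amounts to prescribing $\partial_\rn\bu_0$. Take $\mathbf F(s):=-\dv\bsig(\bu_0)+s\bb$ and $\mathbf T:=\mathbf 0$. Since $|\bt_{0,\rt}|=fp_0$, the pair $(\bu_0,p_0)$ is admissible for $\bL(0)$. Set $\ell(\by):=\int_\Omega\bb\cdot\by$, so that $\ell(\bpsi)>0$ for small $m$.

\step{3}{The contradiction.}
Suppose that $(\bu,p)$ is a solution. Set $\bv:=\bu-\bu_0$ and $\eta:=-v_\rn\geq0$ on $\Gamma_C$. Then:
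\[
\Phi_s(\by)=a(\bv(s),\by)+\int_\Gamma\bt_0\cdot\by-s\,\ell(\by)+\bigl\langle p(s),y_\rn+f|\by_\rt|\bigr\rangle.
\]
By~\eqref{eq:data}, the inequality $\Phi_s(\bpsi)\geq0$ reads $a(\bv(s),\bpsi)\geq s\,\ell(\bpsi)$. With~\eqref{eq:psi}, this gives:
\begin{equation}\label{eq:ex1}
\frac{s\,\ell(\bpsi)}m\leq\int_\Gamma\bt_0\cdot\bv(s)+\kappa_m\int_\Gamma p_0\,\eta(s).
\end{equation}

For $r<r'$, we have $\langle p(r'),u_\rn(r')-u_\rn(r)\rangle\geq0$ and $2a(\bv(r'),\bv(r')-\bv(r))\geq\|\bv(r')\|_a^2-\|\bv(r)\|_a^2$. Sum these over a subdivision of $[0,s]$ and let its mesh tend to zero. Right-continuity and dominated convergence give $\int_{[0,s]}\langle p,\dot u_\rn\rangle\geq0$ and $2\int_{[0,s]}a(\bv,\dot\bu)\geq\|\bv(s)\|_a^2$. Since $\Phi_r\geq0$, the integral of $\Phi_r(\dot\bu)$ over $[0,s]$ vanishes. Therefore:
\begin{equation}\label{eq:ex2}
\frac12\|\bv(s)\|_a^2+\int_\Gamma\bt_0\cdot\bv(s)\leq\int_{[0,s]}r\,\ell(\dot\bu)=o(s)\qquad\text{as }s\to0,
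\end{equation}
because $\var(\bu;[0,s])\to0$.

Finally, extend $\eta(s)\bn$ from $\Gamma_C$ to a field $\by$ supported in $\{x_N\leq0\}$, with $\|\by\|_{H^1}\leq C\|\eta(s)\|_{H^{1/2}(\Gamma_C)}$. We have $\Phi_s(\by)=0$ by~\eqref{eq:p}, and $\langle p(s),\eta(s)\rangle=0$. By~\eqref{eq:korn} and~\eqref{eq:data}:
\[
\int_\Gamma p_0\eta=a(\bv,\by)-s\,\ell(\by)\leq C\bigl(\|\bv\|_a+s\bigr)\Bigl(\|\bv\|_a+\int_\Gamma p_0\eta\Bigr).
\]
As $\|\bv(s)\|_a\to0$, we get $\int_\Gamma p_0\eta\leq C_1(\|\bv\|_a^2+s^2)$ for small $s$. Fix $m$ so small that $C_1\kappa_m\leq1/2$. Adding~\eqref{eq:ex1} and~\eqref{eq:ex2} then yields $s\,\ell(\bpsi)/m\leq o(s)$, which is absurd.\qed

\section{Proof of Theorem~\ref{th:inc}}\label{sec:inc}

\subsection{Estimates for harmonic functions}

Fix $d\in C^{1,1}(\overline\Omega)$, positive in $\Omega$ and equal to the distance to $\Gamma$ near $\Gamma$. Extend the normal to $\Omega$ by $\bn:=-\nabla d$. Let $\cH:H^{1/2}(\Gamma)\to H^1(\Omega)$ be the harmonic extension and $\cN:=\partial_\rn\cH$ the Dirichlet-to-Neumann operator. Both act componentwise on vectors and matrices. We use the following known facts.
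\begin{itemize}
\item For $\varphi\in H^{1/2}(\Gamma)$ and $z\in H^1_0(\Omega)$, the inequalities of Caccioppoli and Hardy and the $L^2$ bound for the Poisson integral hold:
\begin{equation}\label{eq:CH}
\|d\,\nabla\cH\varphi\|_{L^2(\Omega)}\leq C\|\cH\varphi\|_{L^2(\Omega)}\leq C'\|\varphi\|_{L^2(\Gamma)},\qquad\|z/d\|_{L^2}\leq C\|\nabla z\|_{L^2}.
\end{equation}
\item One has $\cN\varphi\in L^2(\Gamma)$ if and only if $\varphi\in H^1(\Gamma)$, and $\|\cN\varphi\|_{L^2}+\|\varphi\|_{L^2}$ is an equivalent norm on $H^1(\Gamma)$. For such $\varphi$ and every Lipschitz vector field $\boldsymbol\xi$ on $\overline\Omega$, Rellich's identity gives:
\begin{equation}\label{eq:rellich}
\Bigl|\int_\Gamma\xi_\rn\bigl(|\cN\varphi|^2-|\nabla_\Gamma\varphi|^2\bigr)+2(\boldsymbol\xi\cdot\nabla_\Gamma\varphi)\,\cN\varphi\Bigr|\leq C\|\nabla\boldsymbol\xi\|_{L^\infty}\|\varphi\|_{H^{1/2}(\Gamma)}^2.
\end{equation}
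See \cite{JK} and \cite[Chapter~4]{McL}.
\item For Lipschitz $b$ and $\varphi\in H^1(\Gamma)$, by \cite[Section~5]{KLS} or \cite[Theorem~1.1]{Sh}:
\begin{equation}\label{eq:comm}
\|\cN(b\varphi)-b\,\cN\varphi\|_{L^2(\Gamma)}\leq C\|b\|_{W^{1,\infty}}\|\varphi\|_{L^2(\Gamma)}.
\end{equation}
\end{itemize}

\begin{lemm}\label{lem:harm}
(i) If $b\in W^{1,\infty}(\Omega)$ and $\varphi\in H^{1/2}(\Gamma)$, then $\cH(b\varphi)-b\,\cH\varphi$ belongs to $H^1_0(\Omega)$ and has norm at most $C\|b\|_{W^{1,\infty}}\|\cH\varphi\|_{L^2(\Omega)}$.

(ii) If $Z\in W^{1,1}(\Omega)\cap C^2(\Omega)$, $Z\geq0$ and $\Delta Z\geq0$, then $\int_\Omega(Z+d\,\Delta Z)\leq C\int_\Gamma Z$.

(iii) If $P\in H^1(\Omega)$ is harmonic and $\bE\in H^1(\Omega;\mathbb R^N)$, then:
\[
\Bigl|\int_\Omega\bE\cdot\nabla P\Bigr|\leq C\int_\Omega d\,|\nabla P|\bigl(|\nabla\bE|+|\bE|\bigr).
\]
\end{lemm}

\pf (i) Let $\phi:=\cH\varphi$ and $z:=\cH(b\varphi)-b\phi$. Since $\int_\Omega\nabla\phi\cdot\nabla(bz)=0$, we have
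$\int_\Omega|\nabla z|^2=-\int_\Omega\nabla(b\phi)\cdot\nabla z=\int_\Omega\nabla b\cdot(z\nabla\phi-\phi\nabla z)$. Now apply~\eqref{eq:CH}.

(ii) Let $d_0\in C^1(\overline\Omega)$ solve $-\Delta d_0=1$ with $d_0=0$ on $\Gamma$. As $\Delta d$ is bounded, the maximum principle gives $d\leq Cd_0$. Multiply $\Delta Z$ by $(d_0-\delta)^+$, integrate by parts and let $\delta\to0$. This gives $\int_\Omega d_0\Delta Z=-\int_\Omega\nabla d_0\cdot\nabla Z=-\int_\Omega Z-\int_\Gamma Z\,\partial_\rn d_0$.

(iii) The matrix $\mathbf Q:=\nabla d\otimes\nabla P+\nabla P\otimes\nabla d-(\nabla d\cdot\nabla P)\mathbf I$ satisfies $\mathbf Q\nabla d=|\nabla d|^2\nabla P$ and $\dv\mathbf Q=(\Delta d)\nabla P$. Testing the last identity with $d\,\bE\in H^1_0$ gives:
\[
\int_\Omega|\nabla d|^2\,\bE\cdot\nabla P=-\int_\Omega d\,\bigl(\mathbf Q:\nabla\bE+(\Delta d)\,\bE\cdot\nabla P\bigr).
\]
It remains to note that $\bigl|1-|\nabla d|^2\bigr|\leq Cd$.\qed

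The next proposition is the source of compactness. The constant $\Lambda$, which measures the aperture of the cone, is arbitrary.

\begin{prop}\label{prop:llogl}
Let $\bX\in H^1(\Omega;\mathbb R^N)$ be harmonic. Assume that, for some $\Lambda>0$ and $r\in L^2(\Gamma)$:
\[
|\bX|\leq\Lambda X_\rn+r\quad\text{on }\Gamma,\qquad\|r\|_{L^2(\Gamma)}+\|\dv\bX\|_{L^2(\Omega)}\leq M.
\]
Then $\int_\Gamma|\bX|\log(1+|\bX|)\leq C$, where $C$ depends only on $\Omega$, $\Lambda$ and $M$.
\end{prop}

\pf Let $P:=\cH(1+|\bX|)$. By the maximum principle, $P\geq1+|\bX|$ in $\Omega$. Hence $\bE:=\bX/P$ belongs to $H^1$, and $|\bE|\leq1$. The divergence theorem gives $\int_\Gamma P\leq C$, and then $\int_\Omega P\leq C$ by Lemma~\ref{lem:harm}(ii). In particular, $\log P$ is bounded in $L^2(\Gamma)$ and in $L^2(\Omega)$. The quantity $I:=\int_\Gamma P\log P$ is finite, because $P\in L^2(\Gamma)$.

Since $P$ and $P\bE$ are harmonic:
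\[
\Delta(P\log P)=|\nabla P|^2/P,\qquad\Delta\bigl(P|\bE|^2\bigr)=2P|\nabla\bE|^2.
\]
Both $P\log P$ and $P|\bE|^2$ are nonnegative and belong to $W^{1,1}(\Omega)$. Lemma~\ref{lem:harm}(ii) yields:
\[
\int_\Omega d\,|\nabla P|^2/P\leq CI,\qquad\int_\Omega d\,P|\nabla\bE|^2\leq C.
\]
We now use the cone condition, the divergence theorem, Lemma~\ref{lem:harm}(iii) and the Cauchy--Schwarz inequality:
\begin{align*}
I&\leq C+\Lambda\int_\Gamma X_\rn\log P=C+\Lambda\int_\Omega(\dv\bX)\log P+\Lambda\int_\Omega\bE\cdot\nabla P\\
&\leq C+C\Bigl(\int_\Omega d\,|\nabla P|^2/P\Bigr)^{1/2}\Bigl(\int_\Omega d\,P\bigl(|\nabla\bE|^2+1\bigr)\Bigr)^{1/2}\leq C+C\sqrt I.
\end{align*}
Hence $I\leq C$.\qed

\subsection{Boundary identities in isotropic elasticity}

The following proposition replaces~\eqref{eq:BC} for a curved and heterogeneous body. In identities on $\Gamma$, the symbol $O(M)$ denotes a function with $L^2(\Gamma)$ norm at most $CM$.

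\begin{prop}\label{prop:lame}
Let $\bU\in H^2(\Omega;\mathbb R^N)$, $\btau:=\bsig(\bU)\bn$ and $M:=\|\bU\|_{H^1}+\|\dv\bsig(\bU)\|_{L^2}$. Set $\Theta:=\gamma\dv\bU$, and let $\bq$ be the tangent field $(\nabla\bU-{}^t\nabla\bU)\bn$ on $\Gamma$. Then:
\begin{gather}
\Theta=\gamma\bigl(2\cN U_\rn-\tau_\rn/\mu\bigr)+O(M),\qquad\bq=\btau_\rt/\mu-2\nabla_\Gamma U_\rn+O(M),\label{eq:L1}\\
\forall\varphi\in H^1(\Gamma),\qquad\Bigl|\int_\Gamma\Theta\,\cN\varphi+\bq\cdot\nabla_\Gamma\varphi\Bigr|\leq CM\|\varphi\|_{H^1(\Gamma)},\label{eq:L2}\\
\bigl\|\dv\cH(\Theta\bn-\bq)\bigr\|_{L^2(\Omega)}\leq CM.\label{eq:L3}
\end{gather}
The constants depend only on $\Omega$, $\lambda$ and $\mu$.
\end{prop}

\pf Let $W_{ij}:=\partial_jU_i-\partial_iU_j$, $\mathbf A:=\Theta\mathbf I+\mathbf W$ and $\kappa:=1-1/\gamma$. The row-wise divergence of $\mathbf A$ is:
\begin{equation}\label{eq:G}
\mathbf G:=\dv\mathbf A=\Delta\bU+\nabla(\kappa\Theta).
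\end{equation}
It differs from $\mu^{-1}\dv\bsig(\bU)$ by at most $C|\nabla\bU|$, so $\|\mathbf G\|_{L^2}\leq CM$. Moreover, $\Delta\Theta=\dv\mathbf G$ and $\Delta W_{ij}=\partial_jG_i-\partial_iG_j$. The harmonic extension $\mathbf B$ of the trace of $\mathbf A$ therefore satisfies:
\begin{equation}\label{eq:B}
\|\mathbf A-\mathbf B\|_{H^1(\Omega)}+\|\mathbf B\|_{L^2(\Omega)}+\|\dv\mathbf B\|_{L^2(\Omega)}\leq CM.
\end{equation}

\step{1}{Proof of \eqref{eq:L2} and \eqref{eq:L3}.}
If $\varphi$ is the trace of a smooth function, then $\phi:=\cH\varphi\in H^2(\Omega)$ and $\mathbf A:\nabla^2\phi=0$. Hence $\int_\Gamma\mathbf A\bn\cdot\nabla\phi=\int_\Omega\mathbf G\cdot\nabla\phi$. Since $\mathbf A\bn=\Theta\bn+\bq$, estimate~\eqref{eq:L2} follows by density.

Next, $\Theta\bn-\bq={}^t\!\mathbf A\bn$ on $\Gamma$. By Lemma~\ref{lem:harm}(i), its harmonic extension differs from ${}^t\mathbf B\bn$ by at most $CM$ in $H^1(\Omega)$. As $\dv({}^t\mathbf B\bn)=\bn\cdot\dv\mathbf B+\mathbf B:\nabla\bn$, estimate~\eqref{eq:L3} follows from~\eqref{eq:B}.

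\step{2}{The normal derivative of $\bU$.}
Let $\theta:=\cH\Theta$. By \eqref{eq:G}, \eqref{eq:B} and \eqref{eq:CH}, the functions $\theta$, $d\,\nabla\theta$, $\Delta\bU+\kappa\nabla\theta$ and $d\,\Delta\bU$ have $L^2(\Omega)$ norms at most $CM$. Take $\varphi\in H^{1/2}(\Gamma)$ and $\phi:=\cH\varphi$. We write $\simeq$ for equality up to $CM\|\varphi\|_{L^2(\Gamma)}$. Green's formula, Lemma~\ref{lem:harm}(i) and~\eqref{eq:CH} give:
\[
\int_\Gamma\varphi\,\bn\cdot(\partial_\rn\bU-\cN\bU)=\int_\Omega\Delta\bU\cdot\cH(\varphi\bn)\simeq\int_\Omega\phi\,\bn\cdot\Delta\bU\simeq-\int_\Omega\kappa\phi\,\bn\cdot\nabla\theta.
\]
The field $\phi\nabla\theta-\theta\nabla\phi$ is divergence-free, and $\kappa d$ vanishes on $\Gamma$. As $\kappa\bn=d\,\nabla\kappa-\nabla(\kappa d)$, we get:
\[
\int_\Omega\kappa\bn\cdot(\phi\nabla\theta-\theta\nabla\phi)=\int_\Omega d\,\nabla\kappa\cdot(\phi\nabla\theta-\theta\nabla\phi)\simeq0.
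\]
On the other hand:
\[
\int_\Omega\kappa\bn\cdot(\phi\nabla\theta+\theta\nabla\phi)=\int_\Gamma\kappa\Theta\varphi-\int_\Omega\theta\phi\dv(\kappa\bn)\simeq\int_\Gamma\kappa\Theta\varphi.
\]
Adding these identities gives $\bn\cdot(\partial_\rn\bU-\cN\bU)=-\kappa\Theta/2+O(M)$. With~\eqref{eq:comm}, this becomes:
\begin{equation}\label{eq:dn}
\bn\cdot\partial_\rn\bU=\cN U_\rn-\tfrac12(\gamma-1)\dv\bU+O(M).
\end{equation}

\step{3}{Proof of \eqref{eq:L1}.}
We have $\tau_\rn/\mu=(\gamma-2)\dv\bU+2\bn\cdot\partial_\rn\bU$. By~\eqref{eq:dn}, this equals $2\cN U_\rn-\dv\bU+O(M)$, which is the first identity. For the second, note that $\btau_\rt/\mu=\bq+2({}^t\nabla\bU\,\bn)_\rt$ and $({}^t\nabla\bU\,\bn)_\rt=\nabla_\Gamma U_\rn-\sum_jU_j\nabla_\Gamma n_j$.\qed

\subsection{The approximate problem and uniform estimates}

We penalize the contact condition, as in~\cite{EJ}. Penalization spoils the identity $\bt_\rt\cdot\nabla h=0$. To keep the error small, we also require the ratio of the friction force to the pressure to be Lipschitz, with a constant much smaller than the penalty stiffness.

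The incremental problem depends on $\bw$ only through $\bw_\rt$ on $\Gamma_C$, by~\eqref{eq:p}. We may therefore assume that $w_\rn=g$ on $\Gamma_C$, at the cost of replacing $R$ by $C(1+R)$. Extend $f$ to a nonnegative Lipschitz function on $\Gamma$. For an integer $k\geq1$, let $\mathscr E_k$ be the set of $k$-Lipschitz fields $\be:\Gamma\to\mathbb R^N$ with $e_\rn=0$ and $|\be|\leq f$. It is convex, it is compact for uniform convergence, and it contains $\mathbf 0$.

\begin{prop}\label{prop:approx}
There exist $\bu^k\in V$ and $\be^k\in\mathscr E_k$ such that, with $\bz^k:=\bu^k-\bw$ and $p^k:=k^3(u^k_\rn-g)^+$:
\begin{align}
&\forall\bv\in V,&&a(\bu^k,\bv)+\int_{\Gamma_C}p^k\,(v_\rn+\be^k\cdot\bv)=\bL(\bv),\label{eq:A1}\\
&\forall\be\in\mathscr E_k,&&\int_{\Gamma_C}p^k\,\be^k\cdot\bz^k\geq\int_{\Gamma_C}p^k\,\be\cdot\bz^k-\frac1k\int_\Gamma|\be|^2.\label{eq:A2}
\end{align}
Moreover:
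\begin{equation}\label{eq:energy}
\|\bu^k\|_a+\|p^k\|_{H^{-1/2}(\Gamma_C)}+\|p^k\|_{L^1}+k^{-3}\|p^k\|_{L^2}^2\leq C_R.
\end{equation}
\end{prop}

\pf Given $\bz\in L^2(\Gamma_C;\mathbb R^N)$, set $p:=k^3z_\rn^+$. Let $\be$ be the unique maximizer over $\mathscr E_k$ of the strictly concave functional $\int_{\Gamma_C}p\,\be\cdot\bz-k^{-1}\int_\Gamma|\be|^2$. By compactness and uniqueness, $\be$ depends continuously on $\bz$. Comparison with $\mathbf 0$ gives $\int_{\Gamma_C}p\,\be\cdot\bz\geq0$. Let $\mathcal T(\bz)$ be the trace on $\Gamma_C$ of the solution $\by\in V$ of:
\[
\forall\bv\in V,\qquad a(\by,\bv)=\bL(\bv)-a(\bw,\bv)-\int_{\Gamma_C}p\,(v_\rn+\be\cdot\bv).
\]
The map $\mathcal T$ is continuous and compact on $L^2(\Gamma_C;\mathbb R^N)$. If $\bz=t\,\mathcal T(\bz)$ with $0<t\leq1$, the choice $\bv=\by$ gives:
\[
\|\by\|_a^2+t^{-1}k^{-3}\|p\|_{L^2}^2\leq\bL(\by)-a(\bw,\by)\leq C_R\|\by\|_a.
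\]
Schaefer's theorem provides a fixed point, and we set $\bu^k:=\bw+\by$. The last display bounds the first and last terms of~\eqref{eq:energy}. Testing~\eqref{eq:A1} with fields that are normal on $\Gamma_C$ bounds the second, and $\|p^k\|_{L^1}=\langle p^k,1\rangle$.\qed

\begin{prop}\label{prop:unif}
Let $\zeta\in C_c^\infty(\mathbb R^N;[0,1])$ with $\Gamma\cap\operatorname{supp}\zeta\subset\Gamma_C$. For all large $k$:
\[
\|\zeta u^k_\rn\|_{H^1(\Gamma)}\leq C,\qquad\|\zeta p^k\|_{L^2}^2\leq Ck,\qquad\int_\Gamma\zeta p^k\log(1+\zeta p^k)\leq C.
\]
The constant $C$ is independent of $k$, and depends on $(\bL,\bw)$ only through $R$.
\end{prop}

\pf We drop the index $k$ and set $\bU:=\zeta\bu$. By~\eqref{eq:A1} and~\eqref{eq:energy}, $\dv\bsig(\bU)$ is bounded in $L^2(\Omega)$, and $\bsig(\bU)\bn+\zeta p(\bn+\be)$ is bounded in $H^{1/2}(\Gamma)$. For each $k$ we have $\zeta p\in H^{1/2}(\Gamma)$. Regularity for the traction problem, in a $C^{1,1}$ domain with Lipschitz coefficients \cite[Theorem~4.18]{McL}, gives $\bU\in H^2(\Omega;\mathbb R^N)$. So Proposition~\ref{prop:lame} applies, with $M\leq C$. Set:
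\[
h:=\zeta g-U_\rn\in H^1(\Gamma),\qquad\rho:=\zeta p/\mu=k^3h^-/\mu.
\]
By~\eqref{eq:energy}, the quantities $\|h\|_{H^{1/2}(\Gamma)}$, $\|\rho\|_{H^{-1/2}(\Gamma)}$ and $k^3\|h^-\|_{L^2}^2$ are bounded. Since $\zeta g\in H^1(\Gamma)$, identities~\eqref{eq:L1} read:
\begin{equation}\label{eq:Tq}
\Theta=\gamma\rho-2\gamma\,\cN h+O(1),\qquad\bq=2\nabla_\Gamma h-\rho\,\be+O(1).
\end{equation}
Inserting them in~\eqref{eq:L2}, we obtain for all $\varphi\in H^1(\Gamma)$:
\begin{equation}\label{eq:master}
\Bigl|\int_\Gamma\gamma(\rho-2\cN h)\,\cN\varphi+(2\nabla_\Gamma h-\rho\,\be)\cdot\nabla_\Gamma\varphi\Bigr|\leq C\|\varphi\|_{H^1(\Gamma)}.
\end{equation}

\step{1}{Testing with the gap.}
Inequality~\eqref{eq:rellich} with $\boldsymbol\xi=\gamma\bn$ gives $\int_\Gamma\gamma|\cN h|^2\geq\int_\Gamma\gamma|\nabla_\Gamma h|^2-C$. Taking $\varphi=h$ in~\eqref{eq:master}, we deduce:
\begin{equation}\label{eq:gap}
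2\int_\Gamma(\gamma-1)|\nabla_\Gamma h|^2\leq\int_\Gamma\gamma\rho\,\cN h-\int_\Gamma\rho\,\be\cdot\nabla_\Gamma h+C\bigl(1+\|h\|_{H^1}\bigr).
\end{equation}
If $\varphi_1,\varphi_2\in H^1(\Gamma)$ are nonnegative and $\varphi_1\varphi_2=0$, then $\int_\Gamma\varphi_1\,\cN\varphi_2\leq0$. Indeed, $|\cH(\varphi_1-\varphi_2)|$ has trace $\varphi_1+\varphi_2$, so the Dirichlet energy of $\cH(\varphi_1+\varphi_2)$ is at most that of $\cH(\varphi_1-\varphi_2)$. Let $b:=(\gamma/\mu)^{1/2}$ and apply this to $b^2h^-$ and $h^+$. Using~\eqref{eq:comm} and the nonnegativity of the operator $\cN$, we get:
\[
\int_\Gamma\gamma\rho\,\cN h\leq-k^3\int_\Gamma b^2h^-\,\cN h^-\leq-k^3\int_\Gamma bh^-\,\cN(bh^-)+Ck^3\|h^-\|_{L^2}^2\leq C.
\]
Since $\be$ is tangent and $k$-Lipschitz, an integration by parts on $\Gamma$ gives:
\[
-\int_\Gamma\rho\,\be\cdot\nabla_\Gamma h=-\frac{k^3}2\int_\Gamma(h^-)^2\dv_\Gamma(\be/\mu)\leq Ck^{-2}\|\rho\|_{L^2}^2.
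\]
As $\inf\gamma>1$, inequality~\eqref{eq:gap} yields:
\begin{equation}\label{eq:s1}
\|h\|_{H^1}^2\leq C+Ck^{-2}\|\rho\|_{L^2}^2.
\end{equation}

\step{2}{Testing with the potential of the pressure.}
Let $c$ be the mean of $\gamma\rho$ on $\Gamma$, and let $\varphi\in H^1(\Gamma)$ be the solution with zero mean of $\cN\varphi=\gamma\rho-c$. Then $|c|+\|\varphi\|_{H^{1/2}}\leq C$ and $\|\varphi\|_{H^1}\leq C(1+\|\cN\varphi\|_{L^2})$. Extend $\be/\gamma$ to a $Ck$-Lipschitz field $\boldsymbol\xi$ on $\overline\Omega$. As $\xi_\rn=0$ on $\Gamma$, inequality~\eqref{eq:rellich} gives:
\[
\int_\Gamma\rho\,\be\cdot\nabla_\Gamma\varphi=\int_\Gamma(\boldsymbol\xi\cdot\nabla_\Gamma\varphi)(\cN\varphi+c)\leq Ck+C\|\varphi\|_{H^1}.
\]
Also, $\int_\Gamma\gamma\rho\,\cN\varphi=\|\cN\varphi\|_{L^2}^2$. Thus~\eqref{eq:master} gives $\|\cN\varphi\|_{L^2}^2\leq Ck+C(1+\|h\|_{H^1})\|\varphi\|_{H^1}$, whence:
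\begin{equation}\label{eq:s2}
\|\rho\|_{L^2}^2\leq C\bigl(k+\|h\|_{H^1}^2\bigr).
\end{equation}
For large $k$, \eqref{eq:s1} and~\eqref{eq:s2} give $\|h\|_{H^1}\leq C$ and $\|\rho\|_{L^2}^2\leq Ck$. These are the first two estimates.

\step{3}{The $L\log L$ estimate.}
Now~\eqref{eq:Tq} reduces to $\Theta=\gamma\rho+O(1)$ and $\bq=-\rho\,\be+O(1)$. The field $\bX:=\cH(\Theta\bn-\bq)$ therefore satisfies, on $\Gamma$:
\[
|\bX|\leq\bigl(1+\|f\|_{L^\infty}\bigr)X_\rn+O(1),\qquad0\leq\rho\leq|\bX|+O(1).
\]
By~\eqref{eq:L3}, Proposition~\ref{prop:llogl} applies to $\bX$, and the third estimate follows.\qed

\subsection{Passage to the limit}

\begin{lemm}\label{lem:lsc}
Let $p^k\geq0$ be integrable functions on $\Gamma_C$ converging weakly to $p$ in $H^{-1/2}(\Gamma_C)$. Assume that $\limsup_k\int_\Sigma p^k\log(1+p^k)<\infty$ for every compact $\Sigma\subset\Gamma_C$. Then $(p^k)$ is equi-integrable on $\Gamma_C$ and converges weakly to $p$ in $L^1$. Moreover:
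\begin{equation}\label{eq:lsc}
0\leq z^k\rightharpoonup z\ \text{ in }H^{1/2}(\Gamma_C)\quad\implies\quad\langle p,z\rangle\leq\liminf_k\,\langle p^k,z^k\rangle.
\end{equation}
\end{lemm}

\pf Given $\delta>0$, choose $\chi$ with compact support $\Sigma\subset\Gamma_C$ and $\|1-\chi\|_{H^{1/2}(\Gamma_C)}\leq\delta$. Then $\int_{\Gamma_C\setminus\Sigma}p^k\leq\langle p^k,|1-\chi|\rangle\leq C\delta$. Together with the bound on $\Sigma$, this proves equi-integrability. Weak convergence in $L^1$ follows from the Dunford--Pettis theorem.

For $t>0$, the functions $\min(z^k,t)$ are uniformly bounded and converge in measure to $\min(z,t)$. Hence $\int p^k\min(z^k,t)\to\int p\min(z,t)$. Letting $t\to\infty$ proves~\eqref{eq:lsc}.\qed

We can now complete the proof of Theorem~\ref{th:inc}. Along a subsequence, $\bu^k\rightharpoonup\bu$ in $V$ and $p^k\rightharpoonup p$ in $H^{-1/2}(\Gamma_C)$. By Proposition~\ref{prop:unif}, Lemma~\ref{lem:lsc} applies, and~\eqref{eq:reg} holds by weak lower semicontinuity. Set $\bz:=\bu-\bw$.

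\step{1}{The limit is admissible.}
By~\eqref{eq:energy}, $\|(u^k_\rn-g)^+\|_{L^2}^2\leq Ck^{-3}$, so $u_\rn\leq g$. Since $p^k(g-u_\rn^k)^+=0$, property~\eqref{eq:lsc} gives $\langle p,g-u_\rn\rangle=0$. By~\eqref{eq:A1}, $\Phi(\bu^k,p^k,\bL;\bv)\geq0$ for all $\bv\in V$, and this passes to the weak limit.

\step{2}{The work of friction.}
We claim that:
\begin{equation}\label{eq:work}
\liminf_k\int_{\Gamma_C}p^k\,\be^k\cdot\bz^k\geq\int_{\Gamma_C}fp\,|\bz_\rt|.
\end{equation}
Fix a Lipschitz tangent field $\be$ with compact support in $\Gamma_C$ and $|\be|\leq f$. Fix also $\delta\in\left]0,1\right[$, and $\zeta$ as in Proposition~\ref{prop:unif}, equal to $1$ on the support of $\be$. We will use~\eqref{eq:A2} after cutting $\be$ off where $\bu^k$ is far from $\bu$ on average.

Let $y^k:=|\bu^k-\bu|$. It is bounded in $H^{1/2}(\Gamma)$ and tends to $0$ in $L^1(\Gamma)$. Let $\bar y^k(x)$ be its mean over $\Gamma\cap B(x,\delta/k)$. Jensen's inequality gives:
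\begin{equation}\label{eq:mean}
\|y^k-\bar y^k\|_{L^2(\Gamma)}^2\leq C\frac\delta k\int_\Gamma\int_\Gamma\frac{|y^k(x)-y^k(x')|^2}{|x-x'|^N}\leq C\frac\delta k.
\end{equation}
Set $c_0:=(1+2\|f\|_{L^\infty})^{-1}$ and:
\[
\chi^k(x):=\min\bigl\{1,\ c_0k\operatorname{dist}\bigl(x,\{\bar y^k>\delta\}\bigr)\bigr\},
\]
with $\chi^k=1$ if that set is empty. Then $\chi^k\be\in\mathscr E_k$ for large $k$. If $\chi^k(x)<1$, the mean of $y^k$ over $\Gamma\cap B(x,(1+c_0^{-1})/k)$ is at least a positive constant depending on $\delta$ but not on $k$. By Fubini's theorem and Chebyshev's inequality, the measure of $\{\chi^k<1\}$ is at most $C_\delta\|y^k\|_{L^1}$, which tends to $0$.

For all $t>0$ we have:
\[
\int_{\Gamma_C}p^k(1-\chi^k)|\bz|\leq t\int_{\Gamma_C\cap\{\chi^k<1\}}p^k+C\bigl\|(|\bz|-t)^+\bigr\|_{H^{1/2}(\Gamma_C)}.
\]
The first term tends to $0$ as $k\to\infty$, by equi-integrability. The second tends to $0$ as $t\to\infty$. Hence $\int p^k\chi^k\be\cdot\bz\to\int p\,\be\cdot\bz$.

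Next, $\bar y^k\leq\delta$ wherever $\chi^k>0$. By~\eqref{eq:mean} and the bound $\|\zeta p^k\|_{L^2}^2\leq Ck$:
\[
\Bigl|\int_{\Gamma_C}p^k\chi^k\be\cdot(\bz^k-\bz)\Bigr|\leq C\delta\|p^k\|_{L^1}+C\|\zeta p^k\|_{L^2}\|y^k-\bar y^k\|_{L^2}\leq C\sqrt\delta,
\]
with $C$ independent of $\delta$. Use $\chi^k\be$ in~\eqref{eq:A2}, let $k\to\infty$, and then let $\delta\to0$. The left-hand side of~\eqref{eq:work} is thus at least $\int p\,\be\cdot\bz$. Finally, $p|\bz|$ is integrable, and we can choose a sequence of such fields $\be$ with $\be\cdot\bz\to f|\bz_\rt|$ almost everywhere on $\Gamma_C$. This proves~\eqref{eq:work}.

\step{3}{Conclusion.}
Take $\bv=\bz^k$ in~\eqref{eq:A1} and drop the nonnegative term $\int p^kz^k_\rn$. By~\eqref{eq:work} and the weak lower semicontinuity of $\|\cdot\|_a$:
\[
a(\bu,\bz)+\bigl\langle p,f|\bz_\rt|\bigr\rangle\leq\bL(\bz).
\]
As $\langle p,z_\rn\rangle=\langle p,u_\rn-g\rangle=0$, this reads $\Phi(\bu,p,\bL;\bu-\bw)\leq0$. The reverse inequality holds by Step~1.\qed

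\section{Proof of Theorem~\ref{th:qs}}\label{sec:qs}

The time discretization and the use of Helly's theorem follow \cite[Section~4]{BI2}. The passage to the limit there relies on strong convergence of the pressures. We will need only~\eqref{eq:lsc}.

\step{1}{Discrete solutions.}
Set $v(s):=s+\var(\bL;[0,s])$. This function is increasing and right-continuous. For each $m\geq1$, there is a finite subdivision $\mathscr P_m=\{0=s_0<\dots<s_{n_m}=S\}$ such that:
\begin{equation}\label{eq:mesh}
v(s_i-)-v(s_{i-1})\leq1/m\qquad\text{for all }i.
\end{equation}
For instance, take $s_i:=\sup\{s\leq S\mid v(s)\leq v(s_{i-1})+1/m\}$. Property~\eqref{eq:mesh} survives refinement, so we may assume $\mathscr P_m\subset\mathscr P_{m+1}$. It also implies that the mesh of $\mathscr P_m$ is at most $1/m$.

Starting from $(\bu_0,p_0)$, let $(\bu_i,p_i)$ be a solution given by Theorem~\ref{th:inc} for the data $(\bL(s_i),\bu_{i-1})$. By condition~$\mathscr S$ and~\eqref{eq:p}:
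\begin{equation}\label{eq:incr}
\|\bu_i-\bu_{i-1}\|_a\leq K\|\bL(s_i)-\bL(s_{i-1})\|,\qquad\|p_i-p_{i-1}\|_{H^{-1/2}}\leq C\|\bL(s_i)-\bL(s_{i-1})\|.
\end{equation}
In particular, $\|\bu_i\|_a\leq\|\bu_0\|_a+Kv(S)$. A single value of $R$ therefore serves at every step, and~\eqref{eq:reg} holds uniformly in $m$ and $i\geq1$.

Let $(\bu^m,p^m,\bL^m)$ be the right-continuous step function equal to $(\bu_i,p_i,\bL(s_i))$ at $s_i$, and set $\Phi^m_s:=\Phi(\bu^m(s),p^m(s),\bL^m(s);\cdot)$. By~\eqref{eq:mesh}, $\bL^m\to\bL$ uniformly. By Helly's theorem, along a subsequence, $(\bu^m(s),p^m(s))\rightharpoonup(\bu(s),p(s))$ for every $s$. For $s\leq s'$ we have:
\[
\|\bu^m(s')-\bu^m(s)\|_a\leq K\bigl(\var(\bL;[s,s'])+1/m\bigr),
\]
and similarly for $p^m$. Hence~\eqref{eq:lip} holds, $(\bu,p)$ belongs to $BV^+$, and $\bu(0)=\bu_0$.

For each $s>0$, Lemma~\ref{lem:lsc} applies to $p^m(s)$ for large $m$. Property~\eqref{eq:lsc} gives $\langle p(s),g-u_\rn(s)\rangle=0$. The other conditions for admissibility pass to weak limits. So $(\bu(s),p(s))$ is admissible for $\bL(s)$, for all $s$.

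\step{2}{An inequality on a fixed subdivision.}
Fix $j$, let $r<r'$ be consecutive points of $\mathscr P_j$, and let $m\geq j$. At the points $s_i$ of $\mathscr P_m$ we have $\Phi^m_{s_i}(\bu_i-\bu_{i-1})=0$. By subadditivity, \eqref{eq:incr} and~\eqref{eq:mesh}:
\begin{align*}
\Phi^m_{r'}\bigl(\bu^m(r')-\bu^m(r)\bigr)&\leq\sum_{r<s_i<r'}\bigl(\Phi^m_{r'}-\Phi^m_{s_i}\bigr)(\bu_i-\bu_{i-1})\\
&\leq C\bigl(v(r')-v(r)\bigr)\bigl(v(r'-)-v(r)\bigr)\leq\frac Cj\bigl(v(r')-v(r)\bigr).
\end{align*}
The step ending at $r'$, which may be large, contributes nothing. We now sum over the intervals of $\mathscr P_j$. With $\Delta\bu^m:=\bu^m(r')-\bu^m(r)$, the sum of the left-hand sides equals:
\[
\frac12\|\bu^m(S)\|_a^2-\frac12\|\bu_0\|_a^2+\sum\Bigl\{\frac12\|\Delta\bu^m\|_a^2-\bL(r')(\Delta\bu^m)+\bigl\langle p^m(r'),\,g-u^m_\rn(r)+f|\Delta\bu^m_\rt|\bigr\rangle\Bigr\}.
\]
The functions paired with $p^m(r')$ are nonnegative. They converge weakly in $H^{1/2}(\Gamma_C)$, being bounded there and convergent in $L^2$. By~\eqref{eq:lsc}, each of these finitely many terms is lower semicontinuous as $m\to\infty$. Therefore:
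\begin{equation}\label{eq:riem}
\sum_{\mathscr P_j}\Phi_{r'}\bigl(\bu(r')-\bu(r)\bigr)\leq Cv(S)/j.
\end{equation}

\step{3}{Conclusion.}
By~\eqref{eq:lip} and the Radon--Nikodym theorem, $\dot\bu=\by\,\dot v$ with $\by\in L^\infty(\dot v;V)$. For $s$ in an interval $\left]r,r'\right]$ of $\mathscr P_j$, let $r_j(s):=r'$, and let $\by_j(s)$ be the $\dot v$-mean of $\by$ on that interval. By homogeneity, the sum in~\eqref{eq:riem} equals $\int\Phi_{r_j(s)}(\by_j(s))\,{\rm d}\dot v$.

The averaging operators are contractions of $L^1(\dot v;V)$, and they converge to the identity on continuous functions. Hence $\by_j\to\by$ in $L^1(\dot v;V)$. The functions $\Phi_s$ are uniformly Lipschitz on $V$. Since $r_j(s)$ decreases to $s$, right-continuity gives $\Phi_{r_j(s)}(\by(s))\to\Phi_s(\by(s))$. By dominated convergence, \eqref{eq:riem} yields $\int_{[0,S]}\Phi_s(\dot\bu)\leq0$. As $\Phi_s\geq0$, the integral vanishes, and $(\bu,p)$ is a solution.

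If $\bL$ is absolutely continuous, then so is $(\bu,p)$, by~\eqref{eq:lip} and~\eqref{eq:p}. The nonnegative function $\Phi_s(\dot\bu(s))$ then has zero Lebesgue integral, so it vanishes almost everywhere.\qed

\noindent\textbf{Remark.} When $N=2$, Theorem~\ref{th:qs} holds for every $g\in H^{1/2}(\Gamma_C)$. The above proof uses the regularity of $g$ only to solve the incremental problems and to obtain~\eqref{eq:lsc}. In the plane, solvability is given by \cite[Theorem~2.13]{BI1}. The proof of \cite[Theorem~4.8]{BI2} shows that $p^m(s)$ converges strongly in $H^{-1/2}(\Gamma_C)$, which implies~\eqref{eq:lsc}.

\end{document}
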